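\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{que}[thm]{Question}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\l}{\lambda}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\rk}{rk}

\title[Bernoulli convolutions]{On the regularity of Bernoulli convolutions for transcendental parameters and for parameters near $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\nu_\l$ be the law of $\sum\pm\l^n$ with independent unbiased signs.
We prove that $\nu_\l(I)\le C_{\l,\e}|I|^{1-\e}$ for every transcendental $\l\in(1/2,1)$, every $\e>0$ and every interval $I$.
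More generally, we find the $L^q$ dimensions, $q>1$, of all homogeneous self-similar measures on $\R$.
We also prove that, if Lehmer's conjecture holds, then $\nu_\l$ has a continuous density for every $\l$ close enough to $1$.
\end{abstract}

\maketitle

For $\l\in(0,1)$, denote by $\nu_\l$ the distribution of
\[
\sum_{n=0}^\infty X_n\l^n,
\]
where the $X_n$ are independent and uniform in $\{-1,1\}$.
This is the Bernoulli convolution with parameter $\l$.
Varj\'u \cite{Var-trans} proved that $\dim\nu_\l=1$ whenever $\l\in(1/2,1)$ is transcendental.
In other words, $\nu_\l([x-r,x+r])=r^{1+o(1)}$ at $\nu_\l$-almost every point $x$.
We are interested in bounds that hold at all points.

\begin{que}\label{qu:frostman}
When does $\nu_\l(I)\le C_\e|I|^{1-\e}$ hold for all $\e>0$ and all intervals $I$?
\end{que}

\begin{que}\label{qu:bounded}
When can one take $\e=0$, so that $\nu_\l$ has a bounded density?
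\end{que}

Solomyak \cite{Sol} showed that $\nu_\l$ is absolutely continuous for almost every $\l\in(1/2,1)$.
There are exceptions: the inverses of Pisot numbers \cite{Erd} and, according to the recent preprint \cite{OA-sing}, some other algebraic numbers.
Shmerkin \cite{Shm}, extending the work of Hochman \cite{Hoc}, established the bound in Question \ref{qu:frostman} under an exponential separation hypothesis.
That hypothesis holds outside a set of parameters of dimension $0$, but it is not known for all transcendental $\l$.
Varj\'u's theorem has lately been generalized to all self-similar measures on the line by OpenAI \cite{OA-dim} and by Kittle and Kogler \cite{KK-overlaps}, who proved the exact overlaps conjecture.
These results, too, concern typical points.

Our first result settles Question \ref{qu:frostman} for transcendental parameters.

\begin{thm}\label{th:main}
Let $\l\in(1/2,1)$ be transcendental and let $\e>0$.
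There is a number $C$ such that $\nu_\l(I)\le C|I|^{1-\e}$ for every interval $I$.
\end{thm}

The Mahler measure of a polynomial $Q=a\prod(x-\xi_j)$ is $M(Q)=|a|\prod\max(1,|\xi_j|)$.
Lehmer's conjecture asserts that, for some $\eta>0$, no $Q\in\Z[x]$ satisfies $1<M(Q)<1+\eta$.
Breuillard and Varj\'u \cite{BV-dim,BV-ent} proved that it implies $\dim\nu_\l=1$ for all $\l$ near $1$.
Our second result is that it implies absolute continuity, and indeed an answer to Question \ref{qu:bounded}, for all $\l$ near $1$.

\begin{thm}\label{th:Lehmer}
If Lehmer's conjecture holds, then there is $a<1$ such that $\nu_\l$ has a continuous density for every $\l\in(a,1)$.
\end{thm}

This is a consequence of the following unconditional statement.

\begin{thm}\label{th:criterion}
For every $\eta\in(0,1)$, there is $a<1$ such that each $\l\in(a,1)$ has at least one of the following properties.
\begin{enumerate}
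\item The Fourier transform of $\nu_\l$ is integrable.
\item For infinitely many $n$, there is $0\neq Q\in\Z[x]$ with $\deg Q\le n$, $M(Q)<1+\eta$ and $|Q(\l)|\le(1-\l)^{2n}$.
\end{enumerate}
\end{thm}

The closest earlier results are about algebraic parameters.
Varj\'u \cite{Var-ac}, Kittle \cite{Kit}, and Kittle and Kogler \cite{KK-ac} proved absolute continuity when $1-\l$ is small in terms of the Mahler measure of $\l$.
Kittle and Kogler \cite{KK-Lp} obtained a continuous density when $1-\l$ is also small in terms of the degree.
In each case the admissible range shrinks to nothing as the Mahler measure grows, so these results do not cover an interval of parameters even under Lehmer's conjecture.

Theorem \ref{th:main} is also a special case of a more general statement.
Let $A\subset\R$ be finite, let $\l\in(0,1)$ and put $\chi=\log\l^{-1}$.
For random variables $X_0,X_1,\ldots$ with values in $A$, we write
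\[
S_n=\sum_{k=0}^{n-1}X_k\l^k,\qquad S=\sum_{k=0}^\infty X_k\l^k,
\]
and we denote the law of $S$ by $\mu$.
For $q>1$, the $L^q$ dimension of $\mu$ is
\[
D_q(\mu)=\lim_{r\to0}\frac{\log\sum_{j\in\Z}\mu([jr,(j+1)r))^q}{(q-1)\log r}.
\]

\begin{thm}\label{th:Lq}
If the $X_n$ are independent and identically distributed, then $D_q(\mu)=\min(1,h_q/\chi)$ for all $q>1$, where
\[
h_q=\lim_{n\to\infty}\frac{-1}{(q-1)n}\log\sum_x\P(S_n=x)^q.
\]
\end{thm}

No separation is assumed here, and exact overlaps are allowed.
The case of exponential separation is due to Shmerkin \cite{Shm}, and Jordan and Rapaport \cite{JR} used it to find the dimension of $\mu$ for dependent digits under the same hypothesis.
We argue in the opposite direction and deduce Theorem \ref{th:Lq} from the next result, in which $H$ denotes Shannon entropy.
Recall that $\mu$ is exact dimensional whenever $(X_n)$ is stationary and ergodic \cite[Theorem 2.8]{FH}.

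\begin{thm}\label{th:ergodic}
If $(X_n)$ is stationary and ergodic, then $\dim\mu=\min(1,h/\chi)$, where $h=\lim H(S_n)/n$.
\end{thm}

One would like to know that $\nu_\l$ is absolutely continuous for every transcendental $\l\in(1/2,1)$.
We do not prove this.
We reach it only near $1$, and only for parameters that lack property (2) of Theorem \ref{th:criterion}.
We also leave open the analogues of Theorems \ref{th:Lq} and \ref{th:ergodic} for unequal contraction ratios.

The idea behind Theorem \ref{th:ergodic} is as follows.
Write $S=S_n+\l^nT_n$.
On all but $o(n)$ small scales, the shape of $\mu$ near $T_n$ can be read off from $S$.
If $\dim\mu<1$, this shape is far from periodic, so it tells us where $T_n$ is, and hence where $S_n$ is.
This costs a small error on each scale.
We can afford it, because nearly all the entropy of $S_n$ lies on $O(n)$ scales.
The principle that approximate translation invariance forces full dimension comes from \cite{Hoc}.
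To count the scales, we use that a sum of many independent copies of $S_n$ has little entropy, an observation that is also central to the proof of the exact overlaps conjecture in \cite{KK-overlaps}.

For Theorem \ref{th:criterion}, we replace the signs by discrete Gaussian digits.
A reverse Minkowski inequality shows that a block of $n$ digits is spread out at scale $e^{-O(n)}$, unless there is a polynomial as in (2).
It is essential to have this scale here, and not the scale $n^{-O(n)}$ that root separation gives in \cite{BV-dim}.
We then combine many disjoint blocks, following the scheme of \cite{Var-ac,Kit,KK-ac}.
A correlation inequality allows us to do so for the integral of the Fourier transform.

Section \ref{sc:prelim} collects the tools that we take from the literature.
Theorem \ref{th:ergodic} is proved in Section \ref{sc:ergodic}, and Theorems \ref{th:main} and \ref{th:Lq} in Section \ref{sc:Lq}.
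Section \ref{sc:Lehmer}, which is independent of these two sections, contains the proofs of Theorems \ref{th:Lehmer} and \ref{th:criterion}.

\section{Preliminaries}\label{sc:prelim}

All logarithms are natural.

\subsection{Information}\label{sc:info}

We write $I(\cdot\,;\cdot)$ for mutual information and $H_2(p)=-p\log p-(1-p)\log(1-p)$.
For a discrete random variable $U$, let $i(U)$ be the random variable that equals $-\log\P(U=u)$ when $U=u$.
Put $i(U|W)=i(U,W)-i(W)$.
We use two facts.

\begin{enumerate}
\item[(I1)] If $U$ determines $U'$ up to $C$ choices, then $i(U,U')-i(U)$ is non-negative and has mean at most $\log C$.
\item[(I2)] The variable $J=i(U|W)-i(U|W,W')$ has mean $I(U;W'|W)$. Since $\E e^{-J}\le1$, its negative part has mean at most $1$.
\end{enumerate}

Let $Y$ be a bounded real random variable, and let $G$ be an independent standard Gaussian.
If $f_r$ is the density of $Y+rG$, then $\E[G|Y+rG=z]=-rf_r'(z)/f_r(z)$.
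De Bruijn's identity \cite[Theorem 17.7.2]{CT} says that the derivative of the differential entropy of $Y+rG$ with respect to $\log r$ is $\E[\E[G|Y+rG]^2]$.
Suppose that $V$ takes finitely many values and that $G$ is independent of $(V,Y)$.
Applying the identity with and without conditioning on $V$, we get
\begin{equation}\label{eq:deBruijn}
-r\frac{d}{dr}I(V;Y+rG)=\E\big(\E[G|Y+rG,V]-\E[G|Y+rG]\big)^2.
\end{equation}

\subsection{Entropy on one scale}\label{sc:scale}

We use the averaged entropy of \cite[Section 2]{Var-ac}.
Let $V$ take finitely many real values and let $\theta$ be an independent uniform element of $[0,1]$.
For integers $s\ge0$, put
\[
V_s=\lfloor2^s(V+\theta)\rfloor,\qquad e_s(V)=H(V_{s+1}|V_s,\theta).
\]
The chain rule gives $\sum_se_s(V)\le H(V)$.
As a function of the law of $V$, the quantity $e_s$ is concave and translation invariant.
Hence it does not decrease when an independent variable is added to $V$.
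If $V$ is uniform on two points at distance $g2^{-s}$ with $g\le1/2$, then $e_s(V)=g\log2$.

\subsection{Discrete Gaussians}

Let $\Lambda$ be a lattice and let $q$ be a positive definite quadratic form on its real span.
We write $\langle\cdot\rangle_q$ for the average over $a\in\Lambda$ with weights proportional to $e^{-q(a)/2}$.
The next lemma is known, see \cite{RS-ineq}.
The doubling trick in the proof of (3) goes back to Ginibre \cite{Gin}.

\begin{lem}\label{lm:Gauss}
Let $\ell$ be a real linear form.
\begin{enumerate}
\item The sum $\sum_{a\in\Lambda}e^{-q(a+z)/2}$ is largest when $z=0$.
\item If $\ell^2\le\rho^2q$, then $\langle e^{t\ell}\rangle_q\le e^{\rho^2t^2/2}$ and $\langle\cos t\ell\rangle_q\ge e^{-\rho^2t^2/2}$ for all $t\in\R$. In particular, $\langle\ell^2\rangle_q\le\rho^2$.
\item If $q'\ge q$, then $\langle\ell^2\rangle_{q'}\le\langle\ell^2\rangle_q$.
\end{enumerate}
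\end{lem}

\begin{proof}
The sum in (1) has positive Fourier coefficients as a function of $z$, which proves (1).

For (2), write $t\ell=q(\cdot,z)$, where $q(z)\le\rho^2t^2$.
The first inequality follows from (1) on completing the square.
By Poisson summation, $\langle\cos t\ell\rangle_q$ is $e^{-q(z)/2}$ times a weighted average of $\cosh q(y,z)$ over a dual lattice, and this gives the second.

For (3), write $q'-q=\sum\ell_j^2$ and differentiate along the segment from $q$ to $q'$.
It is enough to show that $\ell^2$ and $\ell_j^2$ have non-negative covariance for every $q$.
Twice this covariance is $\E[g(a+b)g(a-b)]$, where $g=\ell\ell_j$ and $a,b$ are independent samples.
The pair $(a+b,a-b)$ runs through all pairs that are congruent modulo $2\Lambda$, and $q(a)+q(b)=(q(a+b)+q(a-b))/2$.
So the covariance is a positive multiple of
\[
\sum_{c\in\Lambda/2\Lambda}\Big(\sum_{x\in c}g(x)e^{-q(x)/4}\Big)^2.\qedhere
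\]
\end{proof}

\subsection{A reverse Minkowski inequality}

Now let $\Lambda$ be a lattice in a Euclidean space.
We write $\det\Lambda$ for its covolume in its span, with $\det\{0\}=1$, and we put
\[
\Theta(\Lambda)=\sum_{x\in\Lambda}e^{-|x|^2/2},\qquad\Delta(\Lambda)=\min_{\Lambda'\subset\Lambda}\det\Lambda'\le1,
\]
where the minimum is over sublattices of all ranks.
If $\Lambda'$ is primitive, we identify $\Lambda/\Lambda'$ with the projection of $\Lambda$ orthogonal to $\Lambda'$.
Then $\det(\Lambda/\Lambda')=\det\Lambda/\det\Lambda'$, and Lemma \ref{lm:Gauss}(1) gives
\begin{equation}\label{eq:split}
\Theta(\Lambda)\le\Theta(\Lambda')\Theta(\Lambda/\Lambda').
\end{equation}
A lattice is called stable if $\det\Lambda=\Delta(\Lambda)=1$.

\begin{thm}[\cite{RS-reverse,KL}]\label{th:cover}
The covering radius of a stable lattice of rank $k$ is at most $C\sqrt k$, where $C$ is an absolute constant.
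\end{thm}

Regev and Stephens-Davidowitz \cite[Section 6]{RS-reverse} proved this with $C$ a multiple of the constant in Bourgain's slicing problem.
Klartag and Lehec \cite{KL} proved that the slicing constant is bounded independently of the dimension.
We need the following consequence.

\begin{lem}\label{lm:reverse}
There is an absolute constant $C_0\ge1$ such that $\Theta(\Lambda)\le C_0^{\rk\Lambda}/\Delta(\Lambda)$ for every lattice $\Lambda$.
\end{lem}

\begin{proof}
We use induction on the rank.
Choose a non-zero sublattice $\Lambda_1$ that minimizes $\beta=(\det\Lambda_1)^{1/k}$, where $k=\rk\Lambda_1$.
It is primitive, and $\beta^{-1}\Lambda_1$ is stable.

Suppose that $\beta\le1$.
By Theorem \ref{th:cover}, every $x$ in the Voronoi cell of $y\in\Lambda_1$ satisfies $|x|^2\le2|y|^2+2C^2k$.
The cells have volume $\beta^k$, so
\[
\beta^k\Theta(\Lambda_1)\le e^{C^2k/2}\int_{\R^k}e^{-|x|^2/4}dx=C_0^k.
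\]
Since $\beta^k\Delta(\Lambda/\Lambda_1)\ge\Delta(\Lambda)$, the claim follows from \eqref{eq:split}.

If $\beta>1$, the same computation gives $\Theta(\Lambda_1)\le\Theta(\beta^{-1}\Lambda_1)\le C_0^k$.
In this case $\Delta(\Lambda/\Lambda_1)=1$ by the minimality of $\beta$, and we use \eqref{eq:split} again.
\end{proof}

\section{Proof of Theorem \ref{th:ergodic}}\label{sc:ergodic}

In this section and the next, constants may depend on $A$ and $\l$.
We write
\[
X^n=(X_0,\ldots,X_{n-1}),\qquad T_n=\sum_{k\ge0}X_{n+k}\l^k,\qquad[x]_n=\lfloor\l^{-n}x\rfloor.
\]
Thus $S=S_n+\l^nT_n$, and $T_n$ has law $\mu$.
Let $\alpha=\dim\mu$ and $h_0=\lim H(X^n)/n$.
Exact dimensionality implies that $i([S]_n)/n\to\alpha\chi$ in probability.
As $[S]_n$ takes $O(\l^{-n})$ values, the convergence also holds in $L^1$.
In particular, $F(n):=H([S]_n)=\alpha\chi n+o(n)$.

\begin{lem}\label{lm:info}
As $n\to\infty$, we have $I(S_n;T_n)=o(n)$, $I(S_n;S)=\alpha\chi n+o(n)$ and
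\begin{equation}\label{eq:uniform}
\sup_{j\ge0}\E\big|i([S]_{j+n})-i([S]_j)-\alpha\chi n\big|=o(n).
\end{equation}
\end{lem}

\begin{proof}
By stationarity, $H(X^{j+n})-H(X^j)\ge nh_0$.
Hence the mutual information between a block of $n$ digits and an adjacent block of any length is at most $H(X^n)-nh_0=o(n)$.
This gives $I(S_n;T_n)=o(n)$, and also $I(X^j;[T_j]_n)=o(n)$ uniformly in $j$.

Given $S_n$, each of $[S]_N$ and $[T_n]_{N-n}$ determines the other up to two choices.
Comparing their conditional entropies, we obtain
\begin{equation}\label{eq:increment}
F(N)-F(N-n)=I(S_n;[S]_N)+o(n)
\end{equation}
uniformly in $N\ge n$.
The term $I(S_n;[S]_N)$ is at most $I(S_n;S)$ and tends to it as $N\to\infty$.
The averages of the left side over $N=n,2n,\ldots$ tend to $\alpha\chi n$.
This proves the second claim.

In the next display we allow errors whose $L^1$ norm is $o(n)$ uniformly in $j$.
By (I1) and (I2),
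\begin{align*}
i([S]_{j+n})-i([S]_j)&=i([S]_{j+n}|[S]_j)\ge i([S]_{j+n}|[S]_j,X^j)\\
&=i([T_j]_n|X^j)=i([T_j]_n)=\alpha\chi n.
\end{align*}
Here we used that $X^j$ determines $[S]_j$ up to $O(1)$ choices.
By \eqref{eq:increment}, the mean of the left side is at most $\alpha\chi n+o(n)$, so \eqref{eq:uniform} follows.
\end{proof}

Let $f_r$ be the density of $S+rG$.
We describe the shape of $\mu$ near $y$ at scale $r$ by the function
\[
\psi_r(y):t\mapsto\frac{d}{dt}\log f_r(y+rt).
\]
It belongs to $L^2$ of the standard Gaussian measure, and $\|\cdot\|$ denotes the norm of this space in the present section.

\begin{lem}\label{lm:aperiodic}
Suppose that $\alpha<1$ and let $\e\in(0,1)$.
There are $\kappa,r_0>0$ such that for each $r\le r_0$ there is a set $E_r$ with $\mu(E_r)\ge1-\e$ and
\[
\|\psi_r(y)-\psi_r(y')\|\ge\kappa\quad\text{whenever $y\in E_r$ and $\e r\le|y-y'|\le r$.}
\]
\end{lem}

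\begin{proof}
Let $\l^{j+1}<r\le\l^j$, and let $I$ run through the intervals on which $[\cdot]_j$ is constant.
We have $rf_r\ge c\mu(I)$ on $I$, and $\sum_I\sup_Irf_r\le C$.
It follows that $\E|\log(rf_r(S))+i([S]_j)|=O(1)$.
With $R=\l^{-n}$, we deduce from \eqref{eq:uniform} that
\[
\sup_{r\le1/R}\E\Big|\log\frac{f_{Rr}(S)}{f_r(S)}+(1-\alpha)\chi n\Big|=o(n).
\]
So we can fix $R\ge12$ such that $E_r=\{y:f_{Rr}(y)<f_r(y)/80\}$ has measure at least $1-\e$ for all $r\le r_0:=1/R$.

Suppose that $y'=y+\d r$ with $\e\le|\d|\le1$ and that $\|\psi_r(y)-\psi_r(y')\|<\kappa$.
We show that $y\notin E_r$, if $\kappa$ is small in terms of $R$ and $\e$.
Put $g(t)=f_r(y+rt)$ and $b(t)=\log g(t+\d)-\log g(t)$.
Then $\|b'\|<\kappa$, so the oscillation of $b$ on $[-2R,2R]$ is at most $\e/R$ when $\kappa$ is small.
For $|t|\le1$ and integers $0<j\le R/|\d|$, we get
\[
\log\frac{g(t+j\d)g(t-j\d)}{g(t)^2}=\sum_{k=1}^j\big(b(t+(k-1)\d)-b(t-k\d)\big)\ge-1.
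\]
Hence $g(t+j\d)+g(t-j\d)\ge2e^{-1/2}g(t)\ge g(t)$.
We integrate this over $|t|\le1$ and sum over the multiples $j$ of $\lceil2/|\d|\rceil$, of which there are at least $R/4$.
This yields
\[
\int_{-2R}^{2R}g\ge\frac R4\int_{-1}^1g\ge\frac R4g(0).
\]
The last step holds because $g$ is a mixture of translates of $e^{-t^2/2}$, so that $g(t)+g(-t)\ge2e^{-t^2/2}g(0)$.
Finally, $f_{Rr}(y)$ is the integral of $g$ against the centred Gaussian density of variance $R^2-1$, which exceeds $1/(20R)$ on $[-2R,2R]$.
Therefore $f_{Rr}(y)\ge f_r(y)/80$.
\end{proof}

From now on, we write
\[
V=\l^{-n}S_n,\qquad Y=T_n,\qquad Z=V+Y=\l^{-n}S.
\]
We know nothing about the location of the scales on which $V$ has entropy, but we can bound their number.

\begin{lem}\label{lm:few}
For $\eta\in(0,1)$, we have
\[
\#\{s:e_s(V)\ge\eta\}\le Cn\log(2/\eta),\qquad\sum_{s:e_s(V)<\eta}e_s(V)\le Cn\eta\log(2/\eta).
\]
\end{lem}

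\begin{proof}
Put $\d=\eta^2/8$ and let $U$ be the sum of $K=\lceil\d^{-3}\rceil$ independent copies of $V$.
A sum of $K$ elements of $A$ has at most $(K+1)^{|A|}$ possible values, so $H(U)\le n|A|\log(K+1)$.
We show that $e_{s-4}(U)$ is bounded below by a positive absolute constant whenever $s\ge4$ and $e_s(V)\ge\eta$.
This gives the first bound, and the second follows by applying the first to $\eta/2,\eta/4,\ldots$.

Let $V'$ be a copy of $V$ that is conditionally independent of $V$ given $(V_s,\theta)$.
Since $H_2(p)\le2\sqrt{p(1-p)}$, we have $\P(V_{s+1}\ne V'_{s+1})\ge\eta^2/2=4\d$.
If $V_{s+1}\neq V'_{s+1}$ and $|V-V'|<\d2^{-s}$, then $V+\theta$ is within $\d2^{-s}$ of the midpoint of its dyadic interval of length $2^{-s}$.
That event has probability $2\d$.
Thus $g=2^s|V-V'|$ lies in $[\d,1]$ with probability at least $2\d$.

Take $K$ independent copies of the pair $(V,V')$, and condition on the corresponding unordered pairs.
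As $(V,V')$ is exchangeable, $U$ becomes a constant plus $2^{-s-1}\sum\pm g_k$ with independent unbiased signs.
By Chebyshev's inequality, with probability at least $1/2$ there are at least $\d^{-2}$ indices with $g_k\in[\d,1]$.
In that case, there is a subsum $\Sigma$ of $\sum\pm g_k$ with variance in $[1,2]$.
The Paley--Zygmund and Chebyshev inequalities give
\[
\P(1/2\le|\Sigma|\le8)\ge3/16-1/32>1/8.
\]
Given $|\Sigma|$, the variable $2^{-s-1}\Sigma$ is uniform on two points at distance $2^{-(s-4)}|\Sigma|/16$.
By the facts in Section \ref{sc:scale}, $e_{s-4}(U)\ge\frac12\cdot\frac18\cdot\frac{\log2}{32}$.
\end{proof}

We are ready to prove Theorem \ref{th:ergodic}.
By Lemma \ref{lm:info},
\[
H(S_n)=\alpha\chi n+H(V|Z)+o(n).
\]
In particular, $\alpha\le\min(1,h/\chi)$.
We assume that $\alpha<1$, and it remains to show that $H(V|Z)=o(n)$.

Define $\widetilde\psi_r$ in the same way as $\psi_r$, with the law of $Z$ in place of $\mu$.
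Put
\[
D(r)=\E\|\psi_r(Y)-\widetilde\psi_r(Z)\|^2=\E\big(\E[G|Y+rG]-\E[G|Z+rG]\big)^2.
\]
Observe that $\E[G|Y+rG,V]=\E[G|Z+rG,V]$.
Applying \eqref{eq:deBruijn} to both $Y$ and $Z$, we get
\[
\int_0^1D(r)\frac{dr}r\le2I(V;Y)+2\big(I(V;Z)-I(V;Z+G)\big).
\]
The integer $\lfloor V\rfloor-\lfloor Z+G\rfloor$ has bounded second moment, hence bounded entropy.
So $I(V;Z+G)\ge H(\lfloor V\rfloor)-O(1)\ge F(n)-O(1)$, and Lemma \ref{lm:info} gives
\begin{equation}\label{eq:budget}
\int_0^1D(r)\frac{dr}r=o(n).
\end{equation}

Fix $\eta\in(0,1)$ and $\e\in(0,1/18)$, and take $\kappa,r_0$ from Lemma \ref{lm:aperiodic}.
Call an integer $s\ge0$ regular if there is $r\in[2^{-s},2^{1-s}]$ with $r\le r_0$ and $D(r)\le\e\kappa^2$.
By \eqref{eq:budget}, only $o(n)$ integers are not regular.

Let $s$ be regular and let $r$ be as in the definition.
The following three conditions fail with probabilities at most $\e$, $4\e$ and $4\e$, respectively:
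\begin{itemize}
\item $Z-V\in E_r$;
\item $\|\psi_r(Z-V)-\widetilde\psi_r(Z)\|<\kappa/2$;
\item $V+\theta$ is at distance at least $\e r$ from the midpoint of its dyadic interval of length $2^{-s}$.
\end{itemize}
Fix the values of $Z$, $\theta$ and $V_s$, and suppose that $v,v'$ are two compatible values of $V$ for which all three conditions hold.
Then $|v-v'|\le r$ and $\|\psi_r(Z-v)-\psi_r(Z-v')\|<\kappa$.
By Lemma \ref{lm:aperiodic}, $|v-v'|<\e r$, so $v$ and $v'$ give the same value of $V_{s+1}$.
Thus we can guess which of its two possible values $V_{s+1}$ takes with error probability at most $9\e$.
By Fano's inequality,
\begin{equation}\label{eq:Fano}
H(V_{s+1}|V_s,Z,\theta)\le H_2(9\e).
\end{equation}

Since $V-Z$ is bounded, the chain rule gives
\[
H(V|Z)=O(1)+\sum_{s\ge0}H(V_{s+1}|V_s,Z,\theta).
\]
If $e_s(V)<\eta$, we bound the summand by $e_s(V)$.
Otherwise, we use \eqref{eq:Fano} if $s$ is regular and the bound $\log2$ if it is not.
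By Lemma \ref{lm:few},
\[
\limsup_{n\to\infty}\frac{H(V|Z)}n\le C\big(\eta+H_2(9\e)\big)\log(2/\eta).
\]
Letting $\e\to0$ and then $\eta\to0$ completes the proof.

\section{Proof of Theorems \ref{th:main} and \ref{th:Lq}}\label{sc:Lq}

Let $p$ be the law of $X_0$ in Theorem \ref{th:Lq}.
We may assume that $p(a)>0$ for all $a\in A$.
Write $\mu_n$ for the law of $S_n$ and $\pi_n$ for the law of $[S_n]_n$.
The sequence $\sum_x\mu_n(x)^q$ is supermultiplicative, so the limit $h_q$ exists.
Put $\Sigma_N=\sum_b\pi_N(b)^q$.
Since $[S]_N-[S_N]_N$ is bounded, Theorem \ref{th:Lq} is equivalent to
\begin{equation}\label{eq:goal}
\lim_{N\to\infty}\frac1N\log\Sigma_N=-(q-1)\min(\chi,h_q).
\end{equation}
We have $\Sigma_N\ge\sum_x\mu_N(x)^q$, and H\"older's inequality gives $\Sigma_N\ge c\l^{(q-1)N}$.
So only the upper bound in \eqref{eq:goal} needs proof.

For any probability measure $m$ on $A^{\Z_{\ge0}}$, put
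\[
\Phi_n(m)=H_m(X^n|[S_n]_n)=H_m(X^n)-H_m([S_n]_n),
\]
where the subscript means that the digits have law $m$.
This is a continuous concave function of $m$.
If $j+n\le N$, then $X^j$ and $[S_N]_N$ determine $[\sum_{k<n}X_{j+k}\l^k]_n$ up to $O(1)$ choices.
Writing $\tau$ for the shift, we have therefore
\begin{equation}\label{eq:block}
H_m(X_j,\ldots,X_{j+n-1}|X^j,[S_N]_N)\le\Phi_n(\tau^jm)+C.
\end{equation}
For stationary $m$, it follows that $\Phi_n(m)+2C$ is subadditive.
Hence
\[
\Phi(m):=\lim_n\frac{\Phi_n(m)}n=\inf_n\frac{\Phi_n(m)+2C}n
\]
is upper semicontinuous.
It is also affine, because the entropy of a mixture of two laws is within $\log2$ of the corresponding average of their entropies.
The entropy rate $h_0(m)$ has the same two properties, and so does
\[
\Psi(m)=h_0(m)+(q-1)\Phi(m)+q\E_m\log p(X_0).
\]

\begin{lem}\label{lm:variational}
There is a stationary ergodic measure $m$ such that $\limsup N^{-1}\log\Sigma_N\le\Psi(m)$.
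\end{lem}

\begin{proof}
Let $m_N$ be the probability measure with density $\pi_N([S_N]_N)^{q-1}/\Sigma_N$ with respect to the original law of the digits.
Under $m_N$, the variable $[S_N]_N$ has law $\pi_N^q/\Sigma_N$, while the conditional law of $X^N$ given $[S_N]_N$ is unchanged.
Thus, with entropies and expectations taken under $m_N$,
\begin{align*}
\log\Sigma_N&=H([S_N]_N)+q\E\log\pi_N([S_N]_N)\\
&=H(X^N)+(q-1)\Phi_N(m_N)+q\sum_{j<N}\E\log p(X_j).
\end{align*}
Put $\overline m_N=N^{-1}\sum_{j<N}\tau^jm_N$.
Fix $n$ and cut the digits into blocks of length $n$.
We apply the chain rule and \eqref{eq:block}, average over the $n$ possible positions of the cuts, and use concavity.
This gives
\[
\Phi_N(m_N)\le\frac Nn\big(\Phi_n(\overline m_N)+C\big)+O(n).
\]
In the same way, $H_{m_N}(X^N)\le(N/n)H_{\overline m_N}(X^n)+O(n)$.
Let $N\to\infty$ along a sequence that realizes the upper limit and along which $\overline m_N$ converges weakly to a measure $m$, which is necessarily stationary.
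Letting $n\to\infty$ afterwards, we get the inequality in the lemma.
We can take $m$ ergodic, because an upper semicontinuous affine function on a compact convex set attains its maximum at an extreme point.
\end{proof}

Let $m$ be as in the lemma, and let $\alpha$ be the dimension of the law of $S$ under $m$.
Then $\Phi(m)=h_0(m)-\alpha\chi$, so
\[
\Psi(m)=q\big(h_0(m)+\E_m\log p(X_0)\big)-(q-1)\alpha\chi.
\]
The first term is at most $0$.
If $\alpha=1$, we conclude that $\Psi(m)\le-(q-1)\chi$.

If $\alpha<1$, then $H_m(S_n)=\alpha\chi n+o(n)$ by Theorem \ref{th:ergodic}.
Relative entropy does not increase under the map $X^n\mapsto S_n$, that is,
\[
H_m(X^n)+n\E_m\log p(X_0)\le H_m(S_n)+\E_m\log\mu_n(S_n).
\]
Together with Jensen's inequality, this gives
\[
n\Psi(m)+o(n)\le H_m(S_n)+q\E_m\log\mu_n(S_n)\le\log\sum_x\mu_n(x)^q.
\]
Hence $\Psi(m)\le-(q-1)h_q$.
This proves \eqref{eq:goal} and Theorem \ref{th:Lq}.

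For Theorem \ref{th:main}, note that the $2^n$ sums $\sum_{k<n}\pm\l^k$ are distinct when $\l$ is transcendental.
So $h_q=\log2>\chi$ and $D_q(\nu_\l)=1$ for all $q>1$.
Therefore $\nu_\l(I)^q\le C|I|^{q-2}$ for all intervals with $|I|\le1$, and we take $q>2/\e$.

\section{Proof of Theorems \ref{th:Lehmer} and \ref{th:criterion}}\label{sc:Lehmer}

For $\s>0$, put $\vartheta(\s)=\sum_{j\in\Z}e^{-j^2/2\s^2}$, and let $\phi_\s$ be the characteristic function of the law $e^{-j^2/2\s^2}/\vartheta(\s)$ on $\Z$.
By Poisson summation, $\vartheta(\s)\ge\s$, and $\vartheta(\s)\sim\sqrt{2\pi}\s$ as $\s\to\infty$.
By Lemma \ref{lm:Gauss}(2), $\phi_\s(t)\ge e^{-\s^2t^2/2}$.

Let $a_0,a_1,\ldots$ be independent with characteristic function $\phi=\phi_{1/2}$.
Since $\E a_0^2\le1/4$, we have
\[
\phi(2t)=1-2\E\sin^2(a_0t)\ge1-\tfrac12\sin^2t\ge|\cos t|.
\]
The Fourier transform of $\nu_\l$ is $\prod_k\cos(\l^kt)$.
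So it is integrable provided that $W_\infty(t)=\prod_{k\ge0}\phi(\l^kt)$ is.

For a finite set $B\subset\Z_{\ge0}$, we write
\[
U_B=\sum_{k\in B}a_k\l^k,\qquad W_B(t)=\prod_{k\in B}\phi(\l^kt),\qquad p_B(r)=\E e^{-U_B^2/2r^2}.
\]
Note that $p_B(r)=\E W_B(G/r)$, where $G$ is a standard Gaussian.
All the arithmetic in the proof is contained in the next statement.

\begin{prp}\label{pr:small-ball}
For every $\eta\in(0,1)$, there are $c\in(0,1)$ and $C_1>1$ such that the following holds for all $\l\in(0,1)$, $r>0$ and $n\ge10$.
If $p_{[0,n)}(r)\ge e^{-cn}$, then there is $0\ne Q\in\Z[x]$ with
\[
\deg Q<n,\qquad M(Q)<1+\eta,\qquad|Q(\l)|\le C_1^nr.
\]
\end{prp}

\begin{proof}
Choose $\e\in(0,1/10)$ with $(eC_0)^\e<(1+\eta/2)^{1/2}$.
Then choose $\s$ so large that
\[
\s^\e\ge eC_0\qquad\text{and}\qquad\vartheta(\s)\ge(1+\eta/2)\,\vartheta\big(\s/(1+\eta)\big).
\]
On $[-\pi,\pi]$ we have $\phi(t)\le e^{-c_0t^2}$ with an absolute $c_0>0$.
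By periodicity, $\phi_\s\ge\phi^K$ on $\R$ for some $K=K(\s)\ge1$.
We put $c=\e/K$.

Let $\cP_m$ be the lattice of integer polynomials of degree less than $m$, with the Euclidean norm
\[
|P|^2=\s^{-2}\|P\|_2^2+r^{-2}P(\l)^2,
\]
where $\|P\|_2$ is the $\ell^2$ norm of the coefficients.
For $m\le n$, Jensen's inequality gives
\begin{equation}\label{eq:many}
\Theta(\cP_m)=\vartheta(\s)^m\,\E\prod_{k<m}\phi_\s(\l^kG/r)\ge\vartheta(\s)^mp_{[0,n)}(r)^K\ge\vartheta(\s)^me^{-\e n}.
\end{equation}

Among the sublattices of $\cP_m$ of least covolume, let $\Lambda_m$ be one of maximal rank.
(This is a term of the canonical filtration of \cite{Gra}.)
It is primitive.
Its quotients have covolume at most $1$, and the non-zero sublattices of $\cP_m/\Lambda_m$ have covolume greater than $1$.

Put $d_m=m-\rk\Lambda_m$.
Every sublattice of $\cP_m$ has covolume at least $1$ with respect to $\|\cdot\|_2$, so $\det\Lambda_m\ge\s^{d_m-m}$.
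By \eqref{eq:many} and Lemma \ref{lm:reverse}, $\s^me^{-\e n}\le C_0^m\s^{m-d_m}$.
Hence $\s^{d_m}\le(eC_0)^n$, and so $d_m\le\e n$.

Next we show that
\begin{equation}\label{eq:ideal}
\Lambda_m+x\Lambda_m\subset\Lambda_{m+1}.
\end{equation}
Neither $P\mapsto P$ nor $P\mapsto xP$ increases the norm of a real polynomial.
So under either map, the image of $\Lambda_m$ in $\cP_{m+1}/\Lambda_{m+1}$ has covolume no larger than that of a quotient of $\Lambda_m$.
This is at most $1$, so the image is zero, as required.

If $E\neq0$ is a finite dimensional subspace of $\Q[x]$, then $\dim(E+xE)\ge\dim E+1$, as one sees by considering degrees.
If equality holds and $k=\dim E$, then $E$ has a basis of the form $Q,xQ,\ldots,x^{k-1}Q$.
This is clear for $k=1$.
For $k>1$, the space $E'=\{P\in E:xP\in E\}$ has dimension $k-1$, hence $E'+xE'=E$, and we can use induction.

By \eqref{eq:ideal}, the sequence $d_m$ is therefore non-increasing for $n/2\le m\le n$.
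As $0\le d_m\le\e n$, there is $m\in[n/2,n)$ with $d_{m+1}=d_m$.
For this $m$, we are in the case of equality with $E$ the rational span of $\Lambda_m$.
By Gauss's lemma, there is a primitive $Q\in\Z[x]$ such that
\[
\Lambda_m=Q\cdot\cP_k,\qquad k=m-d_m\ge1.
\]

We estimate $M=M(Q)$.
Replace each factor $x-\xi$ of $Q$ with $|\xi|<1$ by $1-\overline\xi x$.
The resulting real polynomial $\widetilde Q$ has $|\widetilde Q(0)|=M$, and it has the same modulus as $Q$ on the unit circle.
Thus $\|QR\|_2=\|\widetilde QR\|_2$ for every $R=\sum_{j<k}R_jx^j$.
For $j<k$, the coefficient of $x^j$ in $\widetilde QR$ is $\pm MR_j$ plus a linear form in $R_0,\ldots,R_{j-1}$.
We discard the other coefficients and sum over $R_{k-1},\ldots,R_0$ in turn, using Lemma \ref{lm:Gauss}(1).
We obtain
\[
\Theta(\Lambda_m)\le\sum_{R\in\cP_k}e^{-\|\widetilde QR\|_2^2/2\s^2}\le\vartheta(\s/M)^k\le\vartheta(\s/M)^m.
\]
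The lattice $\cP_m/\Lambda_m$ has rank at most $\e n$ and $\Delta(\cP_m/\Lambda_m)=1$.
So \eqref{eq:many}, \eqref{eq:split} and Lemma \ref{lm:reverse} give
\[
\big(\vartheta(\s)/\vartheta(\s/M)\big)^m\le(eC_0)^{\e n}<(1+\eta/2)^{n/2}.
\]
By the choice of $\s$, this forces $M<1+\eta$.

Finally, consider the identity map of the real span of $\Lambda_m$, from the norm $\s^{-1}\|\cdot\|_2$ to the norm $|\cdot|$.
All its singular values are at least $1$, and the largest is at least $\s|Q(\l)|/(r\|Q\|_2)$.
Hence
\[
1\ge\det\Lambda_m\ge\s^{-k}\frac{\s|Q(\l)|}{r\|Q\|_2}.
\]
Since $\|Q\|_2\le2^{\deg Q}M\le2^n$, we get $|Q(\l)|\le(2\s)^nr$.
\end{proof}

We now set up the tools for combining blocks of digits.
Let $U$ be a random variable whose characteristic function $W$ is positive.
Put
\[
\cZ(W;r)=\int W(t)e^{-r^2t^2/2}dt=\frac{\sqrt{2\pi}}r\E e^{-U^2/2r^2},
\]
and let $u(W;r)=-r\frac{d}{dr}\log\cZ(W;r)$ and $v=1-u$.
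Differentiating the two expressions for $\cZ$, we find
\[
u(W;r)=\frac{r^2\int t^2W(t)e^{-r^2t^2/2}dt}{\cZ(W;r)},\qquad v(W;r)=\frac{\E[U^2e^{-U^2/2r^2}]}{r^2\E e^{-U^2/2r^2}}.
\]
In particular, $u,v\in[0,1]$.
When $W=W_B$, we write $\cZ_B$, $u_B$ and $v_B$.
The quantity $u$ plays the role of the detail of a measure in \cite{Kit,KK-ac}.

We also need the characteristic function of $U_B$ localized to a scale $\rho$, namely
\begin{equation}\label{eq:local}
W_{B,\rho}(t)=\frac{\E[e^{itU_B}e^{-U_B^2/2\rho^2}]}{p_B(\rho)}=\frac{1}{\cZ_B(\rho)}\int W_B(y)e^{-\rho^2(t-y)^2/2}dy.
\end{equation}
By Lemma \ref{lm:Gauss}(2), $e^{-\rho^2t^2/2}\le W_{B,\rho}(t)\le1$.

We have $r^2v_B(r)=\langle U_B^2\rangle_q$ for the form $q=4\sum_{k\in B}a_k^2+r^{-2}U_B^2$ on $\Z^B$.
So Lemma \ref{lm:Gauss}(3) has two consequences.
First, $r^2v_B(r)$ is non-decreasing in $r$.
Second, if $B$ is the disjoint union of $B_0,B_1,\ldots,B_m$, then adding $\rho^{-2}\sum_{j\ge1}U_{B_j}^2$ to $q$ shows that
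\begin{equation}\label{eq:compare}
u_B(r)\le u(W_{B_0}W_{B_1,\rho}\cdots W_{B_m,\rho};r).
\end{equation}

\begin{lem}\label{lm:blocks}
Let $w\in(0,1)$ and $m=\lceil w^{-4}\rceil$.
Suppose that $B$ is the disjoint union of $B_1,\ldots,B_m$ and that $v_{B_j}(\rho)\ge w$ for each $j$.
Then $u_B(\rho/w)\le C\sqrt w$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
We rescale so that $\rho=1$.
A variable $U$ with characteristic function $W_{B_j,1}$ is symmetric and has $\E U^2\ge w$.
By Lemma \ref{lm:Gauss}(2), $\E\cosh U\le e^{1/2}$, so $\E U^4\le24$.
Therefore
\[
W_{B_j,1}(t)\le1-wt^2/2+t^4\le e^{-wt^2/4}\qquad\text{for $t^2\le w/4$.}
\]
Let $W=\prod_jW_{B_j,1}$ and $r=1/w$.
The numerator of $u(W;r)$ is at most
\[
r^2\int t^2e^{-mwt^2/4}dt+r^2\int_{t^2>w/4}t^2e^{-r^2t^2/2}dt=O\big(w^{5/2}+we^{-1/(16w)}\big).
\]
The denominator is at least $\int e^{-(m+r^2)t^2/2}dt\ge w^2$.
The lemma follows from \eqref{eq:compare}.
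\end{proof}

\begin{lem}\label{lm:halve}
There is an absolute constant $\d>0$ such that, if $B,B'$ are disjoint and $u_B(\sqrt3r)\le\d$, then
\[
u_{B\cup B'}(r)\le\tfrac12\max\big(u_{B'}(2r),u_{B'}(r/2)\big).
\]
\end{lem}

\begin{proof}
We rescale so that $r=1$, and write $W=W_{B,\sqrt3}$.
By \eqref{eq:local}, $W(t)=e^{-3t^2/2}\E\cosh(3ty)$, where $y$ is random with density proportional to $W_B(y)e^{-3y^2/2}$.
The hypothesis says that $3\E y^2\le\d$, and $W(2t)\le1$ says that $\E\cosh(6ty)\le e^{6t^2}$.
Using $\cosh z-1\le|z|(\cosh2z)^{1/2}$ and the Cauchy--Schwarz inequality, we get
\[
0\le W(t)-e^{-3t^2/2}\le\min\big(1,\sqrt{3\d}\,|t|e^{3t^2/2}\big).
\]
If $\d$ is small enough, it follows that
\[
e^{-2t^2}\le W(t)e^{-t^2/2}\le e^{-2t^2}+\tfrac1{64}e^{-t^2/8}
\]
for all $t$.
By \eqref{eq:compare},
\[
u_{B\cup B'}(1)\le u(W_{B'}W;1)\le\frac{u_{B'}(2)}4+\frac{u_{B'}(1/2)}{16}\cdot\frac{\cZ_{B'}(1/2)}{\cZ_{B'}(2)}.
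\]
The last ratio is at most $4$, because $r\cZ_{B'}(r)$ is non-decreasing.
\end{proof}

We can now prove Theorem \ref{th:criterion}.
Take $c,C_1$ from Proposition \ref{pr:small-ball} and put
\[
L=\log\frac{C_1}{(1-\l)^2},\quad w=\frac c{16L},\quad m=\lceil w^{-4}\rceil,\quad T=\lceil2/w\rceil,\quad J=\lceil9\log T\rceil.
\]
As $\l\to1$, we have $w\to0$, while $Jm$ is bounded by a power of $\log(1/\chi)$.
So there is $a\in(1/2,1)$, depending only on $\eta$, such that for $\l\in(a,1)$ we have $L\ge1$, the bound $C\sqrt w$ in Lemma \ref{lm:blocks} is at most the constant $\d$ in Lemma \ref{lm:halve}, and
\begin{equation}\label{eq:room}
16Jm\chi\le c.
\end{equation}
Fix $\l\in(a,1)$ and suppose that it does not have property (2).
By Proposition \ref{pr:small-ball}, $p_{[0,n)}(e^{-Ln})<e^{-cn}$ for all large $n$.

Write $g_n(y)=v_{[0,n)}(e^{-y})$.
The variance of $U_{[0,n)}$ is bounded in $n$, so $p_{[0,n)}(1)$ is bounded below.
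For large $n$, we have therefore
\[
\int_0^{Ln}g_n(y)dy=\log p_{[0,n)}(1)-\log p_{[0,n)}(e^{-Ln})\ge3cn/4.
\]
Since $g_n\le1$, the set
\[
\Gamma_n=\{y\in[cn/4,Ln]:g_n(y)\ge4w\}
\]
has Lebesgue measure at least $cn/4$.
Moreover, $e^{-2y}g_n(y)$ is non-increasing and $e^{-2\chi}>1/4$.
Hence $g_n(y)\ge w$ whenever $[y,y+\chi)$ meets $\Gamma_n$.

Let $s$ be a large real number.
By a level we mean a power $n$ of $T$ with $\sqrt s\le n\le s/(2L)$.
The number of levels is between $\log s/(3\log T)$ and $\log s$.
To a level $n$ we allot the set of positions
\[
E_n=\{j\in\Z:cn/8\le s-j\chi\le2Ln\}\subset[0,s/\chi].
\]
These sets are pairwise disjoint, because $T>16L/c$.

We claim that if $n$ is a level and $|s'-s|\le cn/16$, then there are at least $4Jmn$ integers $k$ with
\begin{equation}\label{eq:supply}
[k,k+n)\subset E_n\qquad\text{and}\qquad v_{[k,k+n)}(e^{-s'})\ge w.
\end{equation}
Indeed, put $y_k=s'-k\chi$, so that $v_{[k,k+n)}(e^{-s'})=g_n(y_k)$.
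At least $cn/(4\chi)\ge4Jmn$ of the intervals $[y_k,y_k+\chi)$ meet $\Gamma_n$.
For such $k$ and $j\in[k,k+n)$, we have $cn/4-n\chi\le s'-j\chi\le Ln$.
Since $\chi\le c/16$ by \eqref{eq:room}, this implies $j\in E_n$, and the claim follows.

We construct a sequence of pairs $(D,r)$.
We start from $D=[0,N]$ with any integer $N\ge s/\chi$, and $r=e^{-s}$.
We make $J$ steps for each level $n$.
A step removes from $D$ a union of $m$ intervals of length $n$ in $E_n$, and it multiplies $r$ by $2$ or $1/2$.
In particular, we always have $\log r^{-1}=s+O_\l(\log s)$.

To make a step at level $n$, define $s'$ by $e^{-s'}=\sqrt3wr$.
As $n\ge\sqrt s$ and $s$ is large, $|s'-s|\le cn/16$.
At most $Jm$ intervals are ever chosen at this level, and each of them meets fewer than $2n$ of the intervals in \eqref{eq:supply}.
So we can choose, one after the other, $m$ disjoint intervals that satisfy \eqref{eq:supply} and lie in $D$.
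Let $B$ be their union.
By Lemma \ref{lm:blocks}, $u_B(\sqrt3r)\le\d$.
By Lemma \ref{lm:halve}, there is $r'\in\{2r,r/2\}$ with
\[
u_D(r)\le\tfrac12u_{D\setminus B}(r').
\]
The next pair is $(D\setminus B,r')$.

There are at least $3\log s$ steps, and $u\le1$ at the last pair.
Hence
\[
u_{[0,N]}(e^{-s})\le2^{-3\log s}\le s^{-2}.
\]
Letting $N\to\infty$ and using dominated convergence, we get $u(W_\infty;e^{-s})\le s^{-2}$ for all large $s$.
Therefore
\[
\int W_\infty(t)dt=\lim_{r\to0}\cZ(W_\infty;r)=\cZ(W_\infty;1)\exp\Big(\int_0^\infty u(W_\infty;e^{-s})ds\Big)<\infty.
\]
This proves Theorem \ref{th:criterion}.

To deduce Theorem \ref{th:Lehmer}, let $\eta$ be as in Lehmer's conjecture.
A non-zero $Q\in\Z[x]$ with $M(Q)<1+\eta$ then has $M(Q)=1$.
By Kronecker's theorem, each of its roots is $0$ or a root of unity.
Thus $|Q(\l)|\ge(1-\l)^{\deg Q}$ for $\l\in(1/2,1)$, and property (2) cannot hold.
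So for every $\l\in(a,1)$ the Fourier transform of $\nu_\l$ is integrable, and $\nu_\l$ has a continuous density.

\end{document}
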